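# On rational fixed points of finite $p$-groups acting on acyclic low-dimensional varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Serre asked whether a finite $p$-group acting on affine space over a field $k$ of characteristic different from $p$ must fix a $k$-rational point. He singled out the case of an involution of $\mathbb A^3$ over $\mathbb Q$. We show that every finite $p$-group acting on $\mathbb A^3_{\mathbb Q}$ has a rational fixed point, and that for 2-groups this holds over every field of characteristic zero. The main step is to prove that a smooth affine surface with the mod 2 cohomology of a point is unirational over its field of definition. This also gives rational fixed points for all noncyclic finite 2-groups in dimension four.

## 1. Introduction

Throughout, $k$ is a field of characteristic zero, and groups act faithfully by $k$-automorphisms. A variety is *$\mathbb F_p$-acyclic* if its geometric cohomology with coefficients in $\mathbb F_p$ is that of a point.

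By Smith theory, a finite $p$-group acting on $\mathbb A^n_k$ fixes a point over $\bar k$. Serre [S, Section 1] asked whether it fixes a point over $k$, and pointed out that this was unknown even for $k=\mathbb Q$, $n=3$ and a group of order two.

Esnault and Nicaise [EN] gave a positive answer for $n\le2$ and for certain henselian fields. Haution [H] gave one for fields whose absolute Galois group is a pro-$\ell$-group, and for $n=3$ over fertile fields. A field is fertile if every smooth connected variety with a rational point has a dense set of them. Number fields are of none of these kinds, and to our knowledge the case singled out by Serre has remained open. Our first result settles it.

**Theorem 1.** *Every finite $p$-group acting on $\mathbb A^3_{\mathbb Q}$ fixes a rational point. Every finite 2-group acting on $\mathbb A^3_k$ fixes a $k$-rational point, for any field $k$ of characteristic zero.*

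We follow the strategy used by Guazzi, Mecchia and Zimmermann [GMZ] for finite groups acting on acyclic manifolds. The fixed set of a normal $p$-subgroup is again $\mathbb F_p$-acyclic, and when its dimension is at most two the rest of the group has a fixed point on it. In our setting the rest of the group is the Galois group of $k$.

The fixed set is now an algebraic surface, as in [H]. Unlike acyclic real surfaces, acyclic algebraic surfaces have not been classified, and many are of logarithmic general type. The following result replaces the 2-dimensional fixed point lemma of [GMZ].

**Theorem 2.** *A smooth affine $\mathbb F_2$-acyclic surface over $k$ is unirational over $k$. In particular, its $k$-rational points are Zariski dense.*

As in [GMZ], acyclicity is first used to restrict the Sylow 2-subgroups of the acting group. Theorem 2 has the following consequence, which contains Theorem 1.

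**Theorem 3.** *Let a nontrivial finite $p$-group $G$ act on a smooth affine $\mathbb F_p$-acyclic $k$-variety $Y$ of dimension $n\ge3$. The fixed locus $Y^G$ is nonempty and unirational over $k$ in each of the following cases.*

*(i) $p=2$ and $G$ is not isomorphic to a subgroup of $\mathrm{GL}(n-3,\mathbb C)$. This includes every $G$ if $n=3$, and every noncyclic $G$ if $n=4$.*

*(ii) $n=3$ and $G$ is not isomorphic to a subgroup of $k^*$.*

In dimension three and characteristic zero, only cyclic reflection groups of odd order remain, over fields containing the corresponding roots of unity. We do not settle that case, or Serre's question in arbitrary dimension.

Section 2 collects preliminary results. We prove Theorem 2 in Sections 3 and 4, according to whether a minimal model of the surface is a conic bundle or a del Pezzo surface. Theorems 1 and 3 are deduced in Section 5. Section 6 describes a surface on which the main inequality of Section 4 is an equality. This surface also contradicts two conjectures on $\mathbb Q$-acyclic surfaces.

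## 2. Preliminary results

Our statements involve finitely many equations, so we may assume $k\subset\mathbb C$. Curves, components and Picard groups are taken over $\bar k$ unless we say otherwise. The topological Euler characteristic is denoted by $e$.

**Lemma 1.** *Let a finite $p$-group $G$ act on a smooth affine $\mathbb F_p$-acyclic $k$-variety $Y$. Then $F=Y^G$ is a smooth affine $\mathbb F_p$-acyclic $k$-variety. If $F$ has codimension $c$, then $G$ embeds in $\mathrm{GL}(c,\mathbb C)$, and in $k^*$ if $c=1$. If $\dim F\le1$, then $F$ is a $k$-point or $\mathbb A^1_k$.*

*Proof.* Smoothness is standard, and acyclicity is Smith's theorem [B, Chapter III]. The group acts faithfully on each normal space of $F$. If $c=1$, it acts by a character which is constant along the connected variety $F$, and hence Galois invariant. An $\mathbb F_p$-acyclic smooth curve has genus zero and a single point at infinity, which must be $k$-rational. $\square$

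Until the end of Section 4, $F$ is a surface as in Theorem 2. Choose a smooth projective completion $V$ over $k$ whose boundary $D$ has simple normal crossings over $\bar k$. Let $\Gamma$ be the image of the Galois group in $\operatorname{Aut}(\operatorname{Pic}V)$; it is finite. Subgroups of $\Gamma$ correspond to finite extensions of $k$.

**Lemma 2.** *(i) The surface $V$ is geometrically rational, and $D$ is a tree of smooth rational curves. Its components form a basis of $\operatorname{Pic}V\otimes\mathbb Z_2$, where $\mathbb Z_2$ denotes the 2-adic integers.*

*(ii) The surface $V$ has a $k$-point.*

*(iii) A subcurve of $D$ which is disjoint from one of its $\Gamma$-conjugates is negative definite.*

*Proof.* (i) The surface $F$ is $\mathbb Q$-acyclic, so it is geometrically rational by [GPS]. By Lefschetz duality, $H_i(D;\mathbb Z_2)\to H_i(V;\mathbb Z_2)$ is an isomorphism for $i\le2$. This gives the other assertions.

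(ii) The group $\Gamma$ fixes an edge or a vertex of the tree, and a fixed edge is a $k$-point. So let $C$ be a fixed component. It is a conic, and it suffices to find a divisor of odd degree on it.

If a Sylow 2-subgroup of $\Gamma$ fixes another component, it fixes a neighbour of $C$. This gives a point of odd degree. Otherwise all its other orbits on the components have even length. Then the rank $\rho$ of $\operatorname{Pic}V$ is odd, and so is $K_V^2=10-\rho$. An odd multiple of $K_V$ is an invariant integral combination of components of $D$. Intersecting it with $K_V$ shows that $K_V\cdot C$ is odd.

(iii) Otherwise a divisor on the subcurve and its conjugate would span a positive semidefinite plane, contrary to the Hodge index theorem. $\square$

Let $\ell$ be an odd prime. The *corank* of a reduced curve on a smooth surface is the dimension of the null space of its intersection matrix modulo $\ell$. The curve is *degenerate* if its corank is positive. The *branches* of a tree $T$ at a vertex $y$ are the connected components of $T-y$. The next lemma is a version modulo $\ell$ of a result of Parter [Pr].

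**Lemma 3.** *A tree $T$ has corank at least two if and only if it has three degenerate branches at some vertex.*

*Proof.* Take null vectors of three branches at $y$. A combination of them is a null vector of $T$ as soon as it satisfies one linear condition at $y$. This proves one direction.

Conversely, suppose that the corank is at least two. Then some null vector $z$ vanishes at a vertex $y$ but not at all its neighbours. It is nonzero at two neighbours at least, and it restricts to null vectors of the corresponding branches. Pairing with one of these restrictions shows that every null vector of $T$ vanishes at $y$. Hence the null space of $T$ is a hyperplane in the sum of the null spaces of the branches at $y$.

If only two of these branches are degenerate, one of them, $T'$, has corank at least two. It has a null vector $z'\ne0$ vanishing at the neighbour of $y$, and $z'$ is a null vector of $T$. Take a vertex of the support of $z'$ closest to $y$, and let $y'\in T'$ be its neighbour in the direction of $y$. By the preceding paragraph, two branches at $y'$ not containing $y$ are degenerate, and $z$ vanishes at $y'$. The restriction of $z$ shows that the branch containing $y$ is degenerate too. $\square$

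We shall use the following known results.

**Minimal models.** A smooth projective geometrically rational $k$-surface has a birational $k$-morphism onto a minimal surface. This is either a del Pezzo surface of Picard number one over $k$, or a conic bundle of Picard number two over $k$ [I]. The two Picard groups differ by a direct summand which is a permutation module.

A del Pezzo surface of degree at least three with a $k$-point is unirational ([Ma, Sections 29–30], [K]). So is a conic bundle with a $k$-point and at most seven singular fibres [KMe].

**The logarithmic minimal model program** [KMo]. Let $\Delta\le D$ be a reduced divisor defined over $k$. There is a birational $k$-morphism $V\to X$ such that $(X,B)$ is divisorially log terminal, where $B$ is the push-forward of $\Delta$. Over $\bar k$ it is a sequence of contractions of irreducible curves $R$ with $R^2<0$ and $(K+B)\cdot R<0$. One of the following holds at the end.

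(a) $K_X+B$ is nef.

(b) $X$ has Picard number one over $k$, and $-(K_X+B)$ is ample.

(c) There is a $k$-morphism from $X$ onto a curve whose general fibre $f$ is rational, with $B\cdot f\le1$.

At each stage, a point $q\notin B$ is a quotient singularity with local group $G_q$, possibly trivial. A singular point on $B$ is a cyclic quotient singularity. It is resolved by a chain, one end of which meets $B$.

**Adjunction** [FA, Chapters 3 and 16]. For an irreducible curve $R\not\subset B$ of geometric genus $\gamma$,
$$(K_X+B+R)\cdot R=2\gamma-2+\sum\delta_q .\tag{1}$$
The sum runs over the points of the normalization of $R$. We have $\delta_q\ge1$ unless $(X,B+R)$ is purely log terminal at the image point. In that case the point is not on $B$, the curve $R$ meets an end of its resolution chain transversally, and $\delta_q=1-1/|G_q|$.

**Orbifold inequalities.** Put
$$e_{\rm orb}=e(X\setminus B)-\sum_{q\notin B}(1-1/|G_q|).$$
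If $K_X+B$ is nef, then by [FA, Theorem 10.14]
$$0\le(K_X+B)^2\le3e_{\rm orb}.\tag{2}$$
If $B=0$ and $-K_X$ is nef, then $e_{\rm orb}\ge0$ by [KMc, Section 9].

## 3. Proof of Theorem 2 for conic bundles

Run the program over $k$ with $\Delta=D$. A contracted curve $R\not\subset B$ must meet $B$, because $F$ contains no complete curve. By (1), $R\setminus B\cong\mathbb A^1$. Hence $X\setminus B$ is an open subset of $F$, and $B$ is a tree of rational curves. Moreover, either $X\setminus B=F$ or $e(X\setminus B)\le0$.

In case (c), $B$ contains a section defined over $k$. The base has a $k$-point by Lemma 2, so $V$ is rational over $k$.

Assume from now on that (a) or (b) holds. Let $\tilde X$ be the minimal resolution of $X$, and let $\tilde D$ be the preimage of $B$. It is a tree whose components span $\operatorname{Pic}\tilde X\otimes\mathbb Q$. Choose $k$-morphisms
$$V\to\tilde X\to V_0$$
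with $V_0$ minimal. If $V_0$ is a conic bundle, Theorem 2 follows from Lemma 2(ii), [KMe] and the next proposition.

**Proposition 1.** *If $V_0$ is a conic bundle, it has at most seven singular fibres.*

Let $s$ be the number of singular fibres, and let $f$ be the class of a fibre. An element of $\Gamma$ *reverses* a singular fibre if it exchanges its two lines. A subgroup reverses the fibre if one of its elements does. By minimality, $\Gamma$ reverses every singular fibre.

The differences of the two lines in each singular fibre form a basis of a rational representation $W$ of $\Gamma$. It has dimension $s$ and no nonzero invariants. Each element acts by a signed permutation with an even number of sign changes (see [KST]).

**Lemma 4.** *A 2-subgroup $H$ of $\Gamma$ reverses at most three fibres.*

*Proof.* Suppose that $H$ reverses $s'$ fibres. Contract one line in each of the other singular fibres, $H$-equivariantly. The Picard lattice $M$ of the resulting surface is unimodular of rank $s'+2$, and is a direct summand of the $H$-module $\operatorname{Pic}V$.

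Transitive permutation modules of a 2-group are indecomposable over $\mathbb Z_2$. By Lemma 2(i) and the Krull–Schmidt theorem, $M\otimes\mathbb Z_2$ is therefore a permutation module. Since $M^H$ has rank two, there are two orbits, of lengths $2^a$ and $2^b$.

Pairing the orbit sums of a permutation basis with those of the dual basis shows that the discriminant of $M^H$ has 2-part $2^{a+b}$. But $M^H$ contains $K$ and $f$, which span a lattice of discriminant $-4$. So $a+b\le2$, and $s'=2^a+2^b-2\le3$. $\square$

**Lemma 5.** *Let $\Pi$ be a $\Gamma$-set with $\tau$ elements, such that every irreducible constituent of $W$ occurs in $\mathbb Q[\Pi]$. Then $\tau\ge9$ if $s=8$, $\tau\ge8$ if $s=9$, and $\tau\ge7$ if $s\ge10$.*

*Proof.* Suppose not. Replace $\Gamma$ by its image in the symmetric group of $\Pi$, through which it acts on $W$. Thus $\Gamma\subset S_8$. A subgroup of odd order acts on $W$ as on the permutation representation of the fibres. In particular its elements have nonnegative trace.

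Let $H$ be a Sylow 2-subgroup of $\Gamma$. Each singular fibre is reversed by a Sylow 2-subgroup of its stabilizer. So every $\Gamma$-orbit $\Omega$ of singular fibres contains an $H$-orbit, reversed by $H$, whose length is the 2-part of $|\Omega|$. By Lemma 4, the 2-parts of the orbit lengths add up to at most three.

No orbit length is divisible by 9. Otherwise a Sylow 3-subgroup would be generated by two disjoint 3-cycles and would act freely on that orbit. All its nine complex characters would then occur in $W$, whereas only five occur in $\mathbb C[\Pi]$.

For $s=8$ and $s=9$, the possible orbit lengths are therefore
$$(7,1),\ (5,3),\ (7,2),\ (7,1,1),\ (5,3,1),\ (6,3),\ (3,3,3).$$

Consider an orbit of length three in this list. An element fixing its three fibres reverses none of them. Otherwise $H$ would reverse all three, as well as a fibre in another orbit. So $\Gamma$ acts on the corresponding summand of $W$ through $S_3$. That summand is $\chi\oplus\psi$, where $\psi$ is irreducible of dimension two, and $\chi=\det\psi$ is the product of the signs on the orbit.

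Suppose that $\Gamma$ contains a 5-cycle or a 7-cycle. The orbit $\Pi_1$ containing its support is primitive, and has between five and eight points. Then $\mathbb Q[\Pi_1]=\mathbb Q\oplus U$ with $U$ irreducible, since the degree is prime or the action is doubly transitive.

We claim that $W$ is not a multiple of $U$. If $|\Pi_1|\le7$, some element of odd order has no fixed point on $\Pi_1$, and so has trace $-1$ on $U$. If $|\Pi_1|=8$, then $s=8$ and $\dim U=7$. This proves the claim.

Hence $\Pi\setminus\Pi_1$ has two or three points. It follows that $s\le9$ and that there is no 7-cycle. By the list there is an orbit of three fibres. Both $\chi$ and $\psi$ must occur in $\mathbb Q[\Pi\setminus\Pi_1]$, which is impossible.

So the order of $\Gamma$ is divisible only by the primes 2 and 3. The orbit lengths lie in $\{1,2,3,6\}$, and must be $(3,3,3)$ or $(6,3)$. Thus $s=9$ and $\tau\le7$.

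In the case $(3,3,3)$, the three characters $\chi_i$ are nontrivial and their product is trivial. So they are distinct, and so are the $\psi_i$. These constituents have total dimension $9>\tau$, a contradiction.

In the case $(6,3)$, the group $H$ reverses exactly two fibres in the long orbit and one in the short orbit. Choose $u\in H$ which exchanges the first two and reverses the third. Since $u$ has an even number of sign changes, $z=u^2$ reverses exactly the first two. Also, $z$ acts trivially on $\chi\oplus\psi$.

The permutation $z$ moves exactly four points of $\Pi$, all in one orbit $\Pi_1$. Let $Z$ be its normal closure. Then $\chi\oplus\psi$ occurs in $\mathbb Q[\Pi/Z]$. As $S_3$ has no transitive action on four points,
$$5\le|\Pi/Z|\le7-|\Pi_1|/2 .$$
So $\Pi_1$ has four points and consists of two $Z$-orbits. Therefore $\Gamma$ acts on $\Pi_1$ through a subgroup of the dihedral group of order eight, and $z$ is central in $\Gamma$. But then $z$ reverses all six fibres of the long orbit, a contradiction. $\square$

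**Lemma 6.** *The divisor $D$ has at least $s$ horizontal components. If it has exactly $s$, they form a single $\Gamma$-orbit.*

*Proof.* Let $h$ be their number. For a fibre $\Phi$ of $V$, let $n(\Phi)$ be the number of its components outside $D$. Computing the rank of $\operatorname{Pic}V$ from the fibration and from Lemma 2(i) gives
$$h=2+\sum_\Phi\,(n(\Phi)-1).\tag{3}$$

Call $\Phi$ *even* if all its components outside $D$ have even multiplicity. This includes the case $n(\Phi)=0$. Every fibre has a component of multiplicity one. So two even fibres would give a nontrivial relation modulo 2 among the components of $D$. Hence at most one fibre is even.

If an element reverses a fibre, every component which it fixes in that fibre has even multiplicity. Thus each of the $s$ reversed fibres is even or has $n(\Phi)\ge2$. By (3), $h\ge2+(s-1)-1=s$.

Suppose that $h=s$. Then one fibre lies in $D$, the other $s-1$ reversed fibres have two conjugate components outside $D$, and all remaining fibres have $n(\Phi)=1$. Computing the rank of $(\operatorname{Pic}V)^\Gamma$ gives formula (3) with components and fibres replaced by their orbits. It shows that there is exactly one orbit of horizontal components. $\square$

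*Proof of Proposition 1.* Suppose that $s\ge8$. We construct a set $\Pi$ which contradicts Lemma 5.

Root the tree $\tilde D$ at a $\Gamma$-fixed vertex or edge midpoint of $B$. A *limb* consists of a vertex which is moved by the stabilizer of its parent, together with all its descendants. Let $\Pi$ be the set of minimal limbs, and put $\tau=|\Pi|$. These limbs are pairwise disjoint, and none is fixed by $\Gamma$.

A component lying in no limb is fixed by $\Gamma$. Any other component has the same stabilizer as the smallest limb containing it, and this stabilizer contains that of a minimal limb. So every nontrivial orbit of components is a quotient of an orbit in $\Pi$. Hence $\Pi$ satisfies the hypothesis of Lemma 5.

In case (b), formula (1) shows that $\tilde D$ is a chain or a star with three arms. Then $\tau\le3$, a contradiction.

In case (a), let $P$ be the pull-back of $K_X+B$ to $\tilde X$. Let $d_1,d_2,\dots$ be the orders of the singular points of $X$, and put
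$$\omega=\sum(1-1/d_i).$$
By (1) and (2), with $K=K_{\tilde X}$,
$$P\cdot\tilde D=\omega-2,\qquad P^2=P\cdot K+\omega-2,\qquad P^2\le3e(X\setminus B)\le3.\tag{4}$$

We next use the standard computation behind the Noether–Fano inequality for conic bundles. Let $A$ be an invariant rational class on $\tilde X$ which is nonnegative on vertical curves. Write
$$A=-aK_{V_0}+bf-\sum m_iE_i,$$
where the $E_i$ are the total exceptional divisors of $\tilde X\to V_0$. Then $A\cdot f=2a$. Also $0\le m_i\le2a$, since $E_i$ and $f-E_i$ are effective. From $K_{V_0}^2=8-s$ we get
$$A^2+2a\,A\cdot K=(s-8)a^2+\sum m_i(2a-m_i)\ \ge\ (s-8)a^2.\tag{5}$$

We claim that every horizontal component of $\tilde D$ has coefficient greater than $1/2$ in $P-K$. Components of $B$ have coefficient one. So let the component be $T_j$, in a resolution chain $T=T_1+\dots+T_r$ with $T_r$ meeting $B$.

The conjugates of $T_j$ are pairwise disjoint. If $T_j^2=-2$, their sum $A$ would have $A^2<0$ and $A\cdot K=0$, contrary to (5). Hence $T_j^2\le-3$. Write $d(\cdot)$ for the absolute determinant of a chain. The recursion for these determinants gives
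$$d(T)\ge d(T_j+\dots+T_r)>2\,d(T_{j+1}+\dots+T_r).$$
The coefficient of $T_j$ is $1-d(T_{j+1}+\dots+T_r)/d(T)$, so the claim follows.

Put $N=\tilde D\cdot f$ and $2x=P\cdot f$. The number $N$ is even, because a singular fibre consists of two conjugate lines. By Lemma 6 and the claim,
$$N\ge s,\qquad 2x>N/2-2\ge2.$$
Applying (5) to $P$ and using (4), we obtain
$$\omega\le2+\Bigl(1+\frac1{2x}\Bigr)P^2-\frac{(s-8)x}{2}.\tag{6}$$

By nefness, no component of $B$ is an end of $\tilde D$. So every limb contains a resolution chain. If $X\setminus B\ne F$, then $P^2=0$ and $\omega\le2$. This gives $\tau\le4$, a contradiction.

So $X\setminus B=F$, and the intersection matrix of $\tilde D$ is invertible modulo 2. We show that each minimal limb contributes at least $2/3$ to $\omega$.

- If the limb contains an end of $B$, then nefness on that component shows that it contributes at least one.
- Otherwise the limb is a single resolution chain. It cannot be a single $(-2)$-curve, since adding a conjugate with the same parent would give a null vector modulo 2. So it has $d_i\ge3$.

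Therefore $\tau\le3\omega/2$.

If $N\ge10$, then $x>3/2$, and (6) gives
$$\begin{array}{lll}
s=8:&\omega<6,&\tau\le8;\\
s=9:&\omega<21/4,&\tau\le7;\\
s\ge10:&\omega<9/2,&\tau\le6.
\end{array}$$

If $N=8$, then $s=8$ and $x>1$, so $\omega<13/2$ and $\tau\le9$. By Lemma 6 the horizontal components form an orbit of length eight. Hence $\Pi$ has an orbit of length eight. As $\Pi$ has no fixed element, $\tau=8$.

Each case contradicts Lemma 5. This proves Proposition 1. $\square$

## 4. Proof of Theorem 2 for del Pezzo surfaces

If $V_0$ is a del Pezzo surface of degree at least three, it is unirational by Lemma 2(ii). The next proposition therefore completes the proof of Theorem 2.

**Proposition 2.** *Suppose that $V_0$ is a del Pezzo surface of degree one or two, of Picard number one over $k$. Then $V$ is also $k$-birational to a del Pezzo surface of degree at least three, or to a conic bundle with at most six singular fibres.*

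We assume the hypothesis of Proposition 2 throughout this section. We use the computer-assisted classification of Tschinkel and Yang [TY] in the following form: for a del Pezzo surface of degree one or two and Picard number one over $k$, some subgroup $H$ of the Galois group has $H^1(H,\operatorname{Pic})\ne0$.

**Lemma 7.** *There are an odd prime $\ell$ and an element $g\in\Gamma$ of $\ell$-power order with the following property. The $\langle g\rangle$-module $\operatorname{Pic}V$ is the sum of a permutation module and a lattice $M$, on which $g$ acts with order $\ell$, and*
$$H^1(\langle g\rangle,M)\cong(\mathbb Z/\ell)^b\quad\text{with } b\ge2.$$

*Proof.* By Lemma 2(i), the groups $H^1(H,\operatorname{Pic}V)$ have odd order. By [TY], one of them is nonzero for an $\ell$-subgroup $H$, with $\ell$ odd.

Take a minimal model of $V$ over the field corresponding to $H$, and let $M$ be its Picard lattice. Conic bundles and del Pezzo surfaces of degree at least four have no odd torsion in $H^1$ ([Ma], [KST]). So this model has degree at most three, and $H$ acts without invariants on the root lattice $K^\perp$, of type $E_6$, $E_7$ or $E_8$. Type $E_7$ is impossible, since $H$ has odd order and the rank is odd.

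The average trace of $H$ on $K^\perp$ is zero, so some $g\in H$ has negative trace. If $g$ acts with order nine, replace it by its cube. Then $g$ acts with order $\ell$. Its trace is $-3$ on $E_6$, or one of $-1,-2,-4$ on $E_8$. Trace $-1$ occurs only for $\ell=3$.

After localization at $\ell$, a lattice with an action of $\mathbb Z/\ell$ is a sum of $a$ trivial, $b$ cyclotomic and $c$ regular modules. The trace of a generator is $a-b$, and $H^1\cong(\mathbb Z/\ell)^b$.

In degree three the trace on $M$ is $-2$, so $b\ge2$. In degree one we have $M=\mathbb ZK\oplus E_8$, and only trace $-1$ on $E_8$ needs further argument. There $b+c=3$, and the invariant sublattice of $E_8$ has rank two and discriminant group $(\mathbb Z/3)^c$. If $c=2$, dividing its form by 3 would give a definite even unimodular lattice of rank two. No such lattice exists, so $b\ge2$. $\square$

Fix such $\ell$ and $g$. The components of $D$ fixed by $g$ form a subtree. The remaining components form disjoint trees, each attached to one fixed component. We call these the *moving branches*. Their $g$-orbits have length at least $\ell$.

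**Lemma 8.** *There are two orbits of degenerate moving branches, or there is a moving branch of corank at least two.*

*Proof.* Let $L$ be the lattice of $g^\ell$-invariants in $\operatorname{Pic}V$. Let $\Lambda\subset L$ be the lattice of $g^\ell$-invariant divisors supported on the moving branches. Let $T$ be the torsion subgroup of $L/\Lambda$. We take cohomology for the group $\langle g\rangle/\langle g^\ell\rangle$, so that $H^1(L)\cong(\mathbb Z/\ell)^b$.

Since $\Lambda$ is a permutation module, $H^1(L)$ injects into $H^1(L/\Lambda)$. The torsion-free quotient of $L/\Lambda$ has trivial action, so $H^1(T)$ surjects onto $H^1(L/\Lambda)$. As $T$ is finite,
$$|T^g/\ell T^g|\ge|\hat H^0(T)|=|H^1(T)|\ge\ell^2 .$$

An element of order $\ell$ in $T^g$ is represented by $z/\ell$ with $z\in\Lambda$. Modulo $\ell$, the divisor $z$ is a nonzero $g$-invariant null vector of the union of the moving branches. So these invariant null vectors form a space of dimension at least two. Each is determined by its restriction to one branch in each orbit, and the lemma follows. $\square$

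**Lemma 9.** *Let $S$ be a $g$-invariant set of $\sigma$ components of $D$, and suppose that $D-S$ has $m$ degenerate connected components. Then*
$$(1-1/\ell)\,m\le\sigma+2.$$
*Suppose that equality holds and that $S$ contains at least two $g$-orbits. Then $D-S$ contracts to give a surface $X$ with $K_X$ nef and $K_X^2=0$. The degenerate components contract to quotient singularities of order $\ell$, and the others to smooth points.*

*Proof.* Run the program with $\Delta=D-S$ over the field corresponding to $\langle g\rangle$. At each stage, let $Z\subset V$ be the union of $\Delta$ and all curves contracted so far. Its connected components correspond to the connected components of $B$ and to certain points of $X\setminus B$.

Let $m(Z)$ be the number of degenerate connected components of $Z$. Let $\sigma(Z)$ be the rank of $\operatorname{Pic}V$ minus the number of irreducible components of $Z$. Initially
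$$e(V\setminus Z)+\#\pi_0(Z)=\sigma(Z)+2.\tag{7}$$

The curve $Z$ changes only when a curve $R\not\subset B$ is contracted. Then the left side of (1) is negative. So $R$ is homeomorphic to a sphere and meets $B$ at most once. It follows that both sides of (7) drop by one.

Each degenerate component met by $R$ contributes at least $2/3$ to the sum in (1), so $R$ meets at most two of them. If it meets two, some nonzero combination of their null vectors is orthogonal to $R$, and the merged component is degenerate. Thus $m(Z)$ drops by at most one. Consequently
$$(1-1/\ell)\,m(Z)-\sigma(Z)$$
increases strictly at each such step. It remains to bound this number by 2 at the end.

Case (c) does not occur, because $H^1(\langle g\rangle,\operatorname{Pic}V)$ has odd torsion.

In case (a), and in case (b) with $B=0$, we have $e_{\rm orb}\ge0$. By (7),
$$e_{\rm orb}=\sigma(Z)+2-\#\pi_0(B)-\sum_{q\notin B}(1-1/|G_q|).\tag{8}$$
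If the curve over $q$ is degenerate, then $\ell$ divides $|G_q|$. The required bound follows.

In case (b) with $B\ne0$, the divisor $B$ is ample and hence connected. By (1), its preimage on the minimal resolution is a chain of rational curves, or a star with three arms one of which has determinant 2. By Lemma 3, the component $Z_B$ of $Z$ lying over $B$ has corank at most one.

Let $r$ be the dimension of the space of relations among the components of $Z$ in $\operatorname{Pic}V/\ell$. Every relation is a null vector of $Z$. A nonzero relation vanishing on $Z_B$ would define a connected cyclic cover of $X$ of degree $\ell$, unramified near $B$. Since $B$ is simply connected, its preimage would be a disconnected ample divisor, which is impossible. Hence $r\le1$.

The components of $Z$ span a subspace of codimension $\sigma(Z)+r$ in the nondegenerate space $\operatorname{Pic}V/\ell$. The radical of this subspace has dimension at most $\sigma(Z)+r$. Therefore
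$$m(Z)\le\operatorname{corank}Z\le\sigma(Z)+2r\le\sigma(Z)+2,$$
and the bound follows again.

If equality holds in the lemma, then $Z=\Delta$ and the last case does not occur. Formula (8) gives $B=0$, $e_{\rm orb}=0$, and the stated singularities. The Picard number of $X$ over the ground field is the number of orbits in $S$, which excludes (b). So $K_X$ is nef, and $K_X^2=0$ by (2). $\square$

*Proof of Proposition 2.* We first show that both alternatives of Lemma 8 give equality in Lemma 9.

*Case 1: there are two orbits of degenerate moving branches.* Let $v$ and $y$ be the fixed components to which they are attached, and put $S=\{v,y\}$. Then $m\ge2\ell$ and $\sigma\le2$. Lemma 9 forces $\ell=3$, $m=6$ and $v\ne y$.

*Case 2: a moving branch $T$ has corank at least two.* Let $T$ be attached to $v$. By Lemma 3, $T$ has three degenerate branches at some vertex $y$. At least two of these do not meet $v$.

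Let $u$ be the length of the $g$-orbit of $y$; it is a positive power of $\ell$. Applied to this orbit, Lemma 9 gives $2u(1-1/\ell)\le u+2$. Hence $u=\ell=3$. Now put $S=\{v,y,gy,g^2y\}$. Then $\sigma=4$ and $m\ge9$, so equality holds.

In both cases we obtain a contraction $\pi:V\to X$ with $K_X$ nef and $K_X^2=0$. The image $\bar y$ of $y$ passes through three singular points of order three.

We claim that $K_V+D-v$ is not big. This divisor is the sum of the nef divisor $\pi^*K_X$ and an effective divisor with support $D-v$. So the program for $\Delta=D-v$ contracts only components of $\Delta$, and ends in case (a). By Lemma 3, a tree of corank at least two cannot contract to a quotient singularity.

In Case 1, $D-v$ has three components which contract to points of order three, and a further component of corank at least two containing $y$. In Case 2, it has three components of corank at least two. In either case (8), with $\sigma=1$, gives $e_{\rm orb}\le0$. The claim follows from (2).

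Hence $K_X+\varepsilon\bar y$ is not big for small $\varepsilon>0$. This implies $K_X\cdot\bar y=0$ and $\bar y^2\le0$. On the other hand, (1) gives
$$\bar y^2=(K_X+\bar y)\cdot\bar y\ge-2+3\cdot\tfrac23=0.$$
So $\bar y^2=0$, and $(X,\bar y)$ is purely log terminal at the three points.

This excludes Case 2, where $\pi^*\bar y$ is supported on $T$, which is negative definite by Lemma 2(iii).

In Case 1, each of the six singular points is resolved by one $(-3)$-curve or by two $(-2)$-curves. If $j$ points are of the second type, the minimal resolution $X'$ of $X$ has Picard rank $8+j$. Thus
$$0=K_X^2=(2-j)+\frac{6-j}{3},$$
and $j=3$. The roles of $v$ and $y$ are symmetric, so we may assume that $\bar y$ contains the three points of the second type. By pure log terminality, $y$ meets exactly one $(-2)$-curve over each of them on $X'$.

Next we show that $S$ is invariant under all of $\Gamma$. At each of $v$ and $y$, the tree $D$ has three branches of corank exactly one. No other vertex $w$ has this property, for two reasons.

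- A branch at $w$ which meets $S$ contains $v$ or $y$ together with its three degenerate branches. So it has corank at least two.
- At most two branches at $w$ which miss $S$ are degenerate, since the component of $D-S$ containing $w$ has corank at most one.

So $X$ and $X'$ are defined over $k$. The eleven curves $v$, $y$ and the exceptional curves of $X'\to X$ form a basis of $\operatorname{Pic}X'\otimes\mathbb Q$. They fall into five $\Gamma$-orbits: $v$, $y$, the $(-3)$-curves, the $(-2)$-curves meeting $y$, and the other $(-2)$-curves.

The Picard numbers of $X'$ over $\bar k$ and over $k$ therefore differ by six. For a minimal model of $X'$ they differ by at most six. Such a model is a del Pezzo surface of degree at least three or a conic bundle with at most six singular fibres.

This proves Proposition 2, and with it Theorem 2. $\square$

## 5. Proof of Theorems 1 and 3

Let $G$ and $Y$ be as in Theorem 3. By Lemma 1, $Y^G$ is a smooth affine $\mathbb F_p$-acyclic variety. Its dimension is at most two in case (i), and at most one in case (ii).

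If the dimension is at most one, $Y^G$ is a $k$-point or an affine line. If it is two, then $p=2$ and Theorem 2 applies. This proves Theorem 3.

For Theorem 1, take $Y=\mathbb A^3$. Case (i) covers all 2-groups. Case (ii) covers the odd primes over $\mathbb Q$, since $\mathbb Q^*$ has no nontrivial element of odd order. $\square$

## 6. A quotient of the square of the Fermat cubic

The configuration of Case 1 in Section 4 does occur on an acyclic surface. The following example over $\mathbb C$ is an affine version of Beauville's construction with the Fermat quintic [Be].

Let $C$ be the affine curve $x^3+y^3=1$, and let $E$ be its completion. Let $(a,b)\in A=\mu_3\times\mu_3$ act on $C\times C$ by
$$(x,y,x',y')\mapsto(ax,\ by,\ ab\,x',\ ab^{-1}y').$$

The nontrivial stabilizers on the first factor are $\{a=1\}$ and $\{b=1\}$. On the second they are $\{ab=1\}$ and $\{a=b\}$. So the action is free, and $F=(C\times C)/A$ is a smooth affine surface of logarithmic general type, with $e(F)=(-3)^2/9=1$.

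The quotient of either factor by $A$ is an affine line. Since $|A|$ is odd, this gives $H^1(F;\mathbb F_2)=0$. Together with $e(F)=1$, it shows that $F$ is $\mathbb F_2$-acyclic.

The completion $X=(E\times E)/A$ has $K_X\equiv0$ and two boundary curves. The subgroup $\{a=b\}$ has tangent weights $(a^2,a^2)$ at its fixed points, and gives three singular points on one boundary curve. They are resolved by $(-3)$-curves $B_1,B_2,B_3$. The subgroup $\{b=1\}$ has weights $(a,a^2)$, and gives three points of type $A_2$ on the other boundary curve. There are no further singular points.

On the minimal resolution $V$, with boundary $D$, the curves $B_i$ are ends of $D$. Hence
$$K_V\equiv-\tfrac13(B_1+B_2+B_3),\qquad K_V\cdot(K_V+D)=1 .$$
Moreover, $K_V+\frac12D$ is numerically an effective divisor with support $D$, so it is big.

Flenner and Zaidenberg [FZ] conjectured a vanishing of logarithmic tangent cohomology which implies $K_V\cdot(K_V+D)=0$ for every $\mathbb Q$-acyclic surface of logarithmic general type, with $D$ minimal. Palka's Negativity Conjecture [Pa] predicts that $K_V+\frac12D$ has Iitaka dimension $-\infty$. The surface $F$ satisfies neither; we do not know whether this has been noticed before. In particular, the classification in [Pe] of the surfaces satisfying the Negativity Conjecture does not cover all the surfaces of Theorem 2.
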